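\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gar}[1]{\mathbb{G}_{a(#1)}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sk}{\{\!\{F\}\!\}}
\newcommand{\kos}{/\!\!/}
\newcommand{\set}[1]{\left\{ #1 \right\}}

\DeclareMathOperator{\opH}{H}
\newcommand{\Hbul}{\opH^\bullet}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\thick}{thick}

\numberwithin{equation}{subsection}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
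\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{On the cohomological spectrum of the odd primary Steenrod algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Quillen stratification theorem for the mod $p$ Steenrod algebra $\A$ and for all of its Hopf subalgebras, at every odd prime $p$. We show that $\Ext_\A(\Fp,\Fp)$, the $E_2$-term of the Adams spectral sequence, is $F$-isomorphic to the ring of invariant functions on a variety of one-parameter sub-supergroups. We give equations for this variety and solve them. As a consequence we determine the irreducible components of the spectrum of $\Ext_\A(\Fp,\Fp)$. Only two of them come from elementary Hopf subalgebras. The others form a family, indexed by the pairs $1 \leq h \leq m$, that has no counterpart in Palmieri's theorem at the prime $2$.
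\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

A cohomology ring that cannot be computed can often be described modulo nilpotent elements. Quillen \cite{Quillen} did this for finite groups in terms of elementary abelian subgroups, and Suslin, Friedlander, and Bendel \cite{SFB1,SFB2} did it for infinitesimal group schemes in terms of one-parameter subgroups. Drupieski and Kujawa \cite{DK1} took up the same problem for cocommutative Hopf superalgebras, a class that includes the cocommutative graded Hopf algebras of algebraic topology. For infinitesimal unipotent supergroup schemes it was solved in \cite{DK2}, using the detection theorem of Benson, Iyengar, Krause, and Pevtsova \cite{BIKP}.

The Hopf superalgebra whose cohomology has been studied most is infinite-dimensional. It is the mod $p$ Steenrod algebra $\A$, and its cohomology is the $E_2$-term of the Adams spectral sequence for the stable homotopy groups of spheres. For $p=2$, Palmieri \cite{Pal1} showed that $\Ext_\A(\Fp,\Fp)$ is $F$-isomorphic to the invariants in an explicit ring, which is assembled from the elementary Hopf subalgebras of $\A$. The odd primary case was left open there and in \cite{Pal2}.

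There are two difficulties at odd primes. One is to pass from $\A$ to a subalgebra whose dual is a union of finite-dimensional Hopf algebras. Palmieri recently carried out this step \cite{Pal3}, showing that a certain Hopf subalgebra detects nilpotence and that restriction to it gives an $F$-isomorphism. The other is to find the answer itself. Wilkerson \cite[\S6]{Wilkerson} showed that at odd primes the elementary Hopf subalgebras fail to detect nilpotence, already for finite-dimensional subalgebras of $\A$. To our knowledge no description of $\Ext_\A(\Fp,\Fp)$ modulo nilpotents has been available. In this paper we give one, by treating $\A$ as a supergroup and classifying its one-parameter subgroups.

\subsection{Main results}

Let $p$ be an odd prime. Take indeterminates $a_n$ for $n \geq 0$ and $y_{t,s}$ for $0 \leq s < t$, and put $y_{t,s}=0$ for $s \geq t$. Let $R$ be the quotient of $\Fp[a_n,y_{t,s}]$ by the radical of the ideal defined by the relations
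\begin{align}
a_n \, y_{t,s} &= 0 && \text{for } s \geq n, \label{eq:rel1}\\
\sum_{l=1}^{n-1} y_{l,i} \, (y_{n-l,j+l})^{p^l} &= \sum_{l=1}^{n-1} y_{l,j} \, (y_{n-l,i+l})^{p^l} && \text{for } n \geq 2 \text{ and } i,j \geq 0. \label{eq:rel2}
\end{align}
Set $V=\Spec R$. The group $P$ of strict automorphisms of the additive formal group acts on $V$ by the formula \eqref{eq:action} below. In Theorem \ref{thm:main} we construct a ring homomorphism
\[
\psi \colon \Ext_\A(\Fp,\Fp) \longrightarrow R^P
\]
and prove that it is an $F$-isomorphism: its kernel consists of nilpotent elements, and every element of $R^P$ has a $p^e$-th power in its image for some $e$. The theorem applies equally to every Hopf subalgebra of $\A$.

In Theorem \ref{thm:strata} we solve the equations \eqref{eq:rel1} and \eqref{eq:rel2}. The result is a decomposition
\[
V = \bigcup_{0 \leq h \leq m} V_{m,h}
\]
into explicitly parametrized, irreducible, $P$-stable pieces. The pieces $V_{m,0}$ are the varieties of the maximal elementary Hopf subalgebras. Wilkerson's example is accounted for by $V_{1,1}$. In Theorem \ref{thm:components} we deduce that the minimal prime ideals of $\Ext_\A(\Fp,\Fp)$ are indexed by
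\[
\set{(0,0),\ (1,0)} \cup \set{(m,h) : 1 \leq h \leq m}.
\]
These results decide concrete questions about products. For instance, for each $t \geq 1$ there is a non-nilpotent class $z_t \in \Ext_\A(\Fp,\Fp)$ that maps to a power of $y_{t,t-1}$. We show in Corollary \ref{cor:products} that for $s<t$ the product $z_sz_t$ is non-nilpotent if and only if $t=2s$. We do not give generators for the ring $R^P$; the theorem at the prime $2$ is also stated in terms of invariants.

The classification of one-parameter subgroups occupies Section \ref{sec:oneparam}. In Section \ref{sec:reduction} we reduce to a profinite subgroup. A reduction of this kind is due to Palmieri \cite{Pal1,Pal3}, and we include a full proof of the version that we need. The argument combines ideas of Serre \cite{Serre}, of Quillen and Venkov \cite{QV}, and of Hopkins and Smith \cite{HS} with the vanishing properties of Steinberg modules \cite{CPSK}. The main theorems are proved in Section \ref{sec:spectrum}.

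\subsection{Conventions}

Throughout, $p$ is an odd prime, $k=\Fp$, and $K$ denotes an algebraically closed field of characteristic $p$, which is allowed to vary. A \emph{point} of a scheme is a point with values in some $K$. Subgroups are closed sub-supergroup schemes. We write $\Gar{r}$ for the $r$-th Frobenius kernel of the additive group $\Ga$, and $\Ga^-$ for the odd additive group. For the sign conventions of superalgebra we follow \cite[\S2]{DK1}.

\section{Preliminaries}

\subsection{The Steenrod supergroup}

By \cite{Milnor}, the graded dual of $\A$ is $k[\xi_1,\xi_2,\ldots] \otimes \Lambda(\tau_0,\tau_1,\ldots)$. We use the conjugates of Milnor's generators, so that, with $\xi_0=1$,
\[
\Delta(\xi_n) = \sum_{i=0}^n \xi_i \otimes \xi_{n-i}^{p^i} \quad \text{and} \quad \Delta(\tau_n) = 1 \otimes \tau_n + \sum_{i=0}^n \tau_i \otimes \xi_{n-i}^{p^i}.
\]
Let $G$ be the affine supergroup scheme with this coordinate algebra, and let $P$ be its even subgroup. Both are unipotent. A Hopf subalgebra $\mathcal{C} \subseteq \A$ corresponds to a subgroup $G' \subseteq G$. Then $\Ext_{\mathcal{C}}(k,k)=\Hbul(G',k)$, since both sides are computed by the cobar complex of $k[G']$.

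For a commutative $k$-algebra $B$, let $B\sk$ be the ring of skew power series $\sum_{i \geq 0} b_iF^i$, in which $Fb=b^pF$. The \emph{order} of a series is the index of its first nonzero coefficient, and $\ord 0 = \infty$. If we write $\xi=\sum \xi_iF^i$ and $\tau=\sum \tau_iF^i$, then the group law of $G$ becomes
\begin{equation} \label{eq:grouplaw}
(\xi,\tau)(\xi',\tau') = (\xi\xi',\ \tau\xi'+\tau').
\end{equation}
So $P(B)$ is the group of series in $B\sk$ with constant term $1$, and $G$ is the semidirect product of $P$ with a purely odd abelian normal subgroup.

\subsection{Cohomology and Koszul objects} \label{subsec:cohomology}

Let $L$ be an affine supergroup scheme over a field of characteristic $p$. We write $\Hbul(L)$ for its cohomology with trivial coefficients. This is a graded-commutative superalgebra. The classes whose parity agrees with their cohomological degree span a commutative subring $H(L)$. The nilpotent elements of $\Hbul(L)$ form an ideal, which contains all the other homogeneous classes \cite[\S\S2.2--2.3]{DK1}. We may therefore work with $H(L)$. The cobar complex shows that cohomology commutes with filtered colimits of coordinate algebras and of coefficients.

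Let $D^b(L)$ be the bounded derived category of finite-dimensional rational $L$-supermodules, with unit $\mathbf{1}$ and parity change $\Pi$. A \emph{self-map} of $X \in D^b(L)$ is a morphism $X \to \Pi^dX[d]$ for some $d \geq 0$. The symmetry of the tensor square of $\Pi\mathbf{1}[1]$ is the identity, so self-maps can be composed and tensored without signs. A homogeneous class $z \in H(L)$ gives a self-map $z \otimes X$ of each object $X$, naturally in $X$. Write $\mathbf{1} \kos z$ for the cone of $z$. We use three standard facts.
\begin{enumerate}
\item[(K1)] The class $z^2$ acts as zero on $\mathbf{1} \kos z$.
\item[(K2)] If $z \otimes X$ is nilpotent, then $X \in \thick(\mathbf{1} \kos z \otimes X)$.
\item[(K3)] If $g$ is a self-map, then the objects $Y$ for which $g \otimes Y$ is nilpotent form a thick subcategory.
\end{enumerate}
The first and third hold because an endomorphism of an exact triangle that vanishes on two terms has square zero on the third. The second holds because $X$ is, up to shift, a summand of $\mathbf{1} \kos z^n \otimes X$ for large $n$.

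A homomorphism $\chi \colon L \to \Ga$ is the same as an even primitive element of the coordinate algebra, or an even class in $\opH^1(L)$. Let $\beta(\chi) \in \opH^2(L)$ be the class of the cocycle $\sum_{i=1}^{p-1} \frac{1}{p}\binom{p}{i} \chi^i \otimes \chi^{p-i}$. The map $\beta$ is additive, and $\beta(c\chi)=c^p\beta(\chi)$ for scalars $c$. Powers of $\chi$ are always taken in the coordinate algebra.

Call a group scheme over $K$ \emph{additive} if it embeds in some $\Ga^n$. Such a group $E$ is a product of copies of $\Ga$, of groups $\Gar{r}$, and of $\mathbb{Z}/p$ \cite[IV, \S3]{DG}. By \cite[I.4.27]{Jantzen} and the K\"unneth formula,
\begin{equation} \label{eq:additive}
\Hbul(E) = \Lambda(N) \otimes S(\beta N), \quad \text{where } N = \Hom(E,\Ga).
\end{equation}

\subsection{Infinitesimal supergroup schemes}

We rely on two results about finite supergroup schemes. Let $\theta$ be the coordinate on $\Gar{r}$. Then $\Hbul(\Gar{r})$ is generated by classes of degree $1$ and by the classes $x_i=\beta(\theta^{p^{i-1}})$ for $1 \leq i \leq r$.

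\begin{theorem}[{\cite[Theorem 1.14]{SFB1}, \cite[Theorem 5.2]{SFB2}}] \label{thm:SFB}
Let $Q$ be an infinitesimal group scheme of height at most $r$, and let $V_r(Q)$ be the affine scheme of homomorphisms $\Gar{r} \to Q$. Define $H(Q) \to k[V_r(Q)]$ by pulling back along the universal homomorphism and then sending $x_r$ to $1$ and the other generators to $0$. The image of this map contains all $p^r$-th powers.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2]{BIKP}}] \label{thm:BIKP}
Let $L$ be an infinitesimal unipotent supergroup scheme, and suppose that the bracket of any two odd elements of its Lie superalgebra is zero. A class in $H(L)$ is nilpotent if, for every $K$, its restriction to every subgroup of $L_K$ isomorphic to $\Gar{r}$ or $\Gar{r} \times \Ga^-$, with $r \geq 0$, is nilpotent.
\end{theorem}

The theorem in \cite{BIKP} has no hypothesis on brackets and uses all elementary subgroups. Our hypothesis excludes the remaining infinitesimal elementary supergroups, since the group algebra of each has an odd primitive element with nonzero square \cite[\S\S2.1--2.2]{DK2}.

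\section{One-parameter subgroups of the Steenrod supergroup} \label{sec:oneparam}

Let $\cO=k[T^{1/p^\infty}]/(T^p)$, and set $\mu_s=T^{1/p^s}$ for $s \geq 0$. Let $\E$ be the supergroup scheme with coordinate algebra $\cO \otimes \Lambda(\epsilon)$, in which the $\mu_s$ and the odd element $\epsilon$ are primitive. The elements $\mu_{r-1}$ and $\epsilon$ generate the coordinate algebra of a quotient $\E_r \cong \Gar{r} \times \Ga^-$, and $\E$ is the inverse limit of the $\E_r$. In this section we determine all homomorphisms $\E_K \to G_K$.

\subsection{Self-commuting series}

Let $M$ be the $K$-span of the $\mu_s$. It is the space of primitive elements of $\cO_K$. The \emph{height} of $e \in M$ is the least $h$ with $e^{p^h}=0$. If $e$ has height $h$, then $e,e^p,\ldots,e^{p^{h-1}}$ are linearly independent.

Consider a series $\Xi=\sum_{t \geq 1} \Xi_tF^t \in \cO_K\sk$ with all $\Xi_t \in M$. Write $\Xi^{[i]}$ for the series obtained by placing its coefficients in the $i$-th factor of a tensor power of $\cO_K$. We call $\Xi$ \emph{self-commuting} if $\Xi^{[1]}\Xi^{[2]}=\Xi^{[2]}\Xi^{[1]}$. Equivalently,
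\begin{equation} \label{eq:commuting}
\sum_{l=1}^{n-1} \Xi_l \wedge \Xi_{n-l}^{p^l} = 0 \quad \text{in } \Lambda^2(M) \text{ for all } n.
\end{equation}
Conjugation by $P(K)$ preserves this condition. It also preserves the order of $\Xi$, its leading coefficient, and each of the conditions $F^n\Xi=0$. The last of these says that all coefficients of $\Xi$ have height at most $n$.

If $\Xi$ has order $m$ and $F^m\Xi=0$, then $\Xi^{[1]}\Xi^{[2]}=0$, so $\Xi$ is self-commuting. The next proposition describes all other solutions.

\begin{proposition} \label{prop:normal}
Let $\Xi$ have order $m$, let its leading coefficient $e$ have height $h$, and suppose that $F^m\Xi \neq 0$. Then $\Xi$ is self-commuting if and only if $h \leq m$ and, after conjugating $\Xi$ by an element $(1+g_{h-1}F^{h-1}) \cdots (1+g_1F)$ of $P(K)$, there are series
\[
C = F^m + c_1F^{m+1} + \cdots + c_{h-1}F^{m+h-1} \quad \text{and} \quad S
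\]
in $K\sk$ such that
\begin{equation} \label{eq:normal}
\ord(\Xi-eC) \geq m+h \quad \text{and} \quad C\,\Xi = eS.
\end{equation}
In this case $F^{m+h}\Xi=0$ and $F^{m+h-1}\Xi \neq 0$.
\end{proposition}

\begin{proof}
Note first that if $C \in K\sk$ has order $m$, then $F^hC=uF^{m+h}$ for a unit $u \in K\sk$. So $F^hC\,\Xi$ and $F^{m+h}\Xi$ have the same order.

Suppose \eqref{eq:normal} holds. Since $F^he=0$, we get $F^{m+h}\Xi=0$. Then
\begin{equation} \label{eq:square}
\Xi^{[1]}\Xi^{[2]} = (e \otimes 1)\, C\,\Xi^{[2]} = (e \otimes e)S.
\end{equation}
This is symmetric in the two factors, so $\Xi$ is self-commuting.

Conversely, suppose that $\Xi$ is self-commuting. Taking $n=2m$ in \eqref{eq:commuting} gives $e \wedge e^{p^m}=0$, so $h \leq m$. Extend $e,e^p,\ldots,e^{p^{h-1}}$ to a basis of $M$. Conjugation by $1+gF^i$ fixes $\Xi_t$ for $t<m+i$ and adds $ge^{p^i}-g^{p^m}e$ to $\Xi_{m+i}$. Applying this for $i=1,\ldots,h-1$ in turn, we may assume that the $e^{p^i}$-coordinate of $\Xi_{m+i}$ is zero for $1 \leq i<h$. Write $\Xi=eC+\Xi'$, where $C \in K\sk$ and each coefficient of $\Xi'$ has $e$-coordinate zero. Then $C$ has leading term $F^m$, and $\ord \Xi'>m$. Equation \eqref{eq:commuting} now reads
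\begin{equation} \label{eq:split}
e \wedge (C\,\Xi)_n + \sum_l \Xi'_l \wedge \Xi_{n-l}^{p^l} = 0.
\end{equation}

Let $j$ be least with $\Xi_j^{p^m} \neq 0$. For $n=m+j$, only the term $l=m$ of \eqref{eq:commuting} can be nonzero. Hence $\Xi_j^{p^m}=ce$ for some scalar $c \neq 0$. In particular $F^{m+h-1}\Xi \neq 0$.

We claim that $\ord \Xi' \geq m+h$. Suppose instead that $\ord \Xi'=m+i$ with $1 \leq i<h$. Take $n=m+i+j$ in \eqref{eq:split} and project to $\Lambda^2(M/Ke)$. The terms with $l>m+i$ vanish by the choice of $j$, and we are left with
\[
c^{p^i} \, \Xi'_{m+i} \wedge e^{p^i} = 0 \quad \text{in } \Lambda^2(M/Ke).
\]
Thus $\Xi'_{m+i} \in Ke+Ke^{p^i}$. But its coordinates at $e$ and at $e^{p^i}$ are zero, so $\Xi'_{m+i}=0$. This contradiction proves the claim.

Next we claim that $F^{m+h}\Xi=0$. If not, let $t$ be least with $\Xi_t^{p^{m+h}} \neq 0$, so that $F^{m+h}\Xi$ has order $m+h+t$. By the first claim, the sum in \eqref{eq:split} vanishes for $n<m+h+t$. For these $n$ we get $(C\,\Xi)_n \in Ke$. It follows that $F^hC\,\Xi$ has order at least $m+2h+t$. Since $h \geq 1$, this contradicts the first paragraph of the proof.

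The sum in \eqref{eq:split} therefore vanishes for all $n$, so $C\,\Xi=eS$ for some $S \in K\sk$. Finally, deleting the terms of $C$ of degree at least $m+h$ does not affect \eqref{eq:normal}.
\end{proof}

\begin{corollary} \label{cor:cube}
If $\Xi$ is self-commuting, then $\Xi^{[1]}\Xi^{[2]}\Xi^{[3]}=0$, and $\Xi_t^{p^t}=0$ for all $t$.
\end{corollary}

\begin{proof}
The $t$-th coefficient of a conjugate of $\Xi$ is a linear combination of elements $\Xi_l^{p^i}$ with $l \leq t$. So both conclusions are invariant under conjugation. They are clear if $F^m\Xi=0$ for $m=\ord \Xi$, so we may assume \eqref{eq:normal}. The first then follows from \eqref{eq:square}, because $F^me=0$. For the second, if $m \leq t<m+h$, then $\Xi_t \in Ke$ has height at most $h \leq t$. If $t \geq m+h$, then $\Xi_t$ has height at most $m+h$.
\end{proof}

\subsection{The variety of one-parameter subgroups}

Encode a point of $V=\Spec R$ by the pair of series
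\[
a = \sum_{n \geq 0} a_nF^n \quad \text{and} \quad \Xi = \sum_{t \geq 1} \Big( \sum_s y_{t,s}\,\mu_s \Big) F^t.
\]
The left side of \eqref{eq:rel2} is the coefficient of $(\mu_i \otimes \mu_j)F^n$ in $\Xi^{[1]}\Xi^{[2]}$. So \eqref{eq:rel2} says that $\Xi$ is self-commuting. If $a$ has order $n$, then $a=uF^n$ for a unit $u$, so \eqref{eq:rel1} says that $a\,\Xi=0$. By Corollary \ref{cor:cube}, the convention $y_{t,s}=0$ for $s \geq t$ excludes no solutions. Thus
\[
V(K) = \set{(a,\Xi) : \Xi \text{ is self-commuting and } a\,\Xi=0}.
\]
The group $P$ acts on $V$ by
\begin{equation} \label{eq:action}
g \cdot (a,\Xi) = (ag^{-1},\ g\,\Xi g^{-1}).
\end{equation}
This action is polynomial in the coordinates, and $R \otimes k[P]$ is reduced, so $R$ is a rational $P$-module.

\begin{theorem} \label{thm:homs}
For $v=(a,\Xi) \in V(K)$, the formulas
\begin{equation} \label{eq:nu}
\xi = 1+\Xi+\tfrac{1}{2}\Xi^2 \quad \text{and} \quad \tau=\epsilon a
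\end{equation}
define a homomorphism $\nu_v \colon \E_K \to G_K$. The map $v \mapsto \nu_v$ is a bijection from $V(K)$ to $\Hom(\E_K,G_K)$, and it takes the action \eqref{eq:action} to conjugation.
\end{theorem}

\begin{proof}
A homomorphism from the even part of $\E_K$ to $G_K$ is a series $\xi \in P(\cO_K)$ with $\Delta(\xi)=\xi^{[1]}\xi^{[2]}$. Let $\lambda \colon \cO_K \to M$ be the projection that kills all monomials in $T$ other than the $\mu_s$. It commutes with $p$-th powers. Because $p$ is odd, it kills the product of any two elements of $M$.

Given such a homomorphism $\xi$, put $\Xi=\lambda(\xi)$. Since $\E$ is commutative, $\xi^{[1]}$ and $\xi^{[2]}$ commute. Applying $\lambda \otimes \lambda$ shows that $\Xi$ is self-commuting. Moreover $\Xi$ determines $\xi$: if two homomorphisms agree in degrees less than $t$, then the difference of their $t$-th coefficients is primitive, and so is fixed by $\lambda$.

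Conversely, let $\Xi$ be self-commuting. We have $\Delta(\Xi)=\Xi^{[1]}+\Xi^{[2]}$. The two summands commute, and by Corollary \ref{cor:cube} every product of three of them is zero. So $\xi=1+\Xi+\frac{1}{2}\Xi^2$ is a homomorphism, and $\lambda(\xi)=\Xi$.

The homomorphisms $\Ga^- \to G_K$ are the pairs $(1,\epsilon a)$ with $a \in K\sk$. By \eqref{eq:grouplaw}, the pair $(1,\epsilon a)$ commutes with $(\xi,0)$ if and only if $a(\xi-1)=0$. As $\xi-1=\Xi(1+\frac{1}{2}\Xi)$, this is equivalent to $a\,\Xi=0$. This establishes the bijection. The statement about conjugation follows from \eqref{eq:grouplaw}.
\end{proof}

\subsection{Strata}

\begin{definition}
For $m \geq 0$, let $V_{m,0}$ be the set of pairs $(a,\Xi)$ with $\ord a \geq m$, $\ord \Xi \geq m$, and $F^m\Xi=0$. For $1 \leq h \leq m$, let $V_{m,h}$ be the set of points of $V$ such that $\ord \Xi=m$, the coefficient $\Xi_m$ has height $h$, and $F^m\Xi \neq 0$. Let $I_{m,h} \subseteq R$ be the ideal of functions that vanish on $V_{m,h}$, over all fields $K$.
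\end{definition}

All of these sets are $P$-stable. The set $V_{m,0}$ is the coordinate subspace of $V$ with coordinates $a_n$ and $y_{t,s}$ for $n,t \geq m$ and $s<m$. It consists of the homomorphisms into the subgroup $E_m \subseteq G$ defined by $\tau_n=0$ for $n<m$, by $\xi_t=0$ for $0<t<m$, and by $\xi_t^{p^m}=0$ for $t>0$. The $E_m$ correspond to the maximal elementary Hopf subalgebras of $\A$; see \cite{Pal2}.

\begin{theorem} \label{thm:strata}
Let $\Sigma=\set{(0,0),(1,0)} \cup \set{(m,h) : 1 \leq h \leq m}$.
\begin{enumerate}
\item Every point of $V$ lies in some $V_{m,h}$ with $0 \leq h \leq m$, and each ideal $I_{m,h}$ is prime.
\item For each $\sigma \in \Sigma$ there is an element of $R$ that lies in $I_{\sigma'}$ for all $\sigma' \in \Sigma \setminus \set{\sigma}$, but not in $I_\sigma$.
\item The minimal primes of $R$ are the ideals $I_\sigma$ for $\sigma \in \Sigma$.
\end{enumerate}
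\end{theorem}

\begin{proof}
(1) Let $(a,\Xi)$ be a point of $V$. If $\Xi=0$, then it lies in $V_{0,0}$. Otherwise set $m=\ord \Xi$. If $F^m\Xi=0$, then the point lies in $V_{n,0}$ for $n=\min(m,\ord a)$. If not, then it lies in some $V_{m,h}$ by Proposition \ref{prop:normal}.

The ideals $I_{m,0}$ are plainly prime, so let $h \geq 1$. By Proposition \ref{prop:normal}, the points of $V_{m,h}$ are obtained from the following data:
\begin{itemize}
\item scalars $g_1,\ldots,g_{h-1}$ and $c_1,\ldots,c_{h-1}$, which give an element $g \in P(K)$ and a series $C=uF^m$ as in the proposition;
\item an element $e=\sum_{s<h} e_s\mu_s$ with $e_{h-1} \neq 0$;
\item series $a$ and $S \neq 0$ in $K\sk$, of orders at least $m+h$ and $2m+h$, respectively;
\item a series $\Theta=\sum_{t \geq m+h} \sum_s \theta_{t,s}\mu_sF^t$ with $F^m\Theta=u^{-1}eS$.
\end{itemize}
The corresponding point is $g^{-1} \cdot (a,\,eC+\Theta)$. Here we have used $Ce=0$ to rewrite the second condition of \eqref{eq:normal}. In the last item the $\theta_{t,s}$ with $s<m$ are arbitrary. For $s \geq m$, the scalar $\theta_{t,s}$ is the $p^m$-th root of a polynomial in the $c_i$, the $e_i$, and the coefficients of $S$ of degree at most $t+m$. The conditions $e_{h-1} \neq 0$ and $S \neq 0$ are dense open conditions on the free parameters. So $I_{m,h}$ is the kernel of a homomorphism from $R$ to the perfection of a polynomial ring, and it is prime.

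(2) Let $h \geq 1$, and let $d_{m,h}(n)$ be the transcendence degree of the subring of $R/I_{m,h}$ generated by the $a_t$ and $y_{t,s}$ with $t \leq n$. These functions involve $(m+2)n+O(1)$ of the free parameters. On the other hand, when $g=1$ and $t \geq m+h$, the functions $a_t$ and $y_{t,0},\ldots,y_{t,m-1}$ are themselves free parameters, and
\begin{equation} \label{eq:toprow}
(y_{t,m+h-1})^{p^m} = e_{h-1}S_{t+m}.
\end{equation}
Hence $d_{m,h}(n)=(m+2)n+O(1)$. It follows that $I_{m',h'} \not\subseteq I_{m,h}$ whenever $m'<m$ and $h' \geq 1$.

For $\sigma=(0,0)$ take the element $a_0$, and for $\sigma=(1,0)$ take $a_1y_{1,0}$. Now let $\sigma=(m,h)$ with $h \geq 1$. Put $n=m+h$ and $f=a_n\,y_{n,n-1}\,y_{m,h-1}$. Then $f \notin I_\sigma$ by \eqref{eq:toprow}. On $V_{m',h'}$, the first factor of $f$ vanishes if $m'+h'>n$, the second vanishes if $m'+h'<n$, and the third vanishes if $m'>m$. Apart from $\sigma$, this leaves only finitely many pairs $(m',h') \in \Sigma$, all with $m'<m$ and $h' \geq 1$. For each of them, multiply $f$ by an element of $I_{m',h'} \setminus I_\sigma$. The product has the required property.

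(3) By (1), every prime of $R$ contains some $I_{m,h}$. For $m \geq 2$, the parametrization shows that $V_{m-1,1}$ is dense in the coordinate subspace spanned by $V_{m,0}$ and the $y_{m-1,0}$-axis. So $I_{m-1,1} \subseteq I_{m,0}$. Thus every prime contains some $I_\sigma$ with $\sigma \in \Sigma$, and by (2) there are no inclusions among these.
\end{proof}

\section{Reduction to a profinite subgroup} \label{sec:reduction}

The results of Section \ref{sec:oneparam} will be compared with cohomology through finite supergroup schemes. To reach these from $G$ we must pass to the kernels of homomorphisms onto $\Ga$, which have infinite index. Steinberg modules will take the place of the permutation modules that one would use for a subgroup of finite index.

\subsection{Steinberg modules} \label{subsec:steinberg}

In this subsection let $L$ be an affine supergroup scheme over a field of characteristic $p$. Let $\chi \colon L \to \Ga$ be a homomorphism with kernel $L'$, and set $b_i=\beta(\chi^{p^i})$ for $i \geq 0$.

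Let $W$ be the space of polynomials of degree less than $p$ on $\Ga$, with the translation action. Let $W_r=W \otimes W^{(1)} \otimes \cdots \otimes W^{(r-1)}$, where the superscripts denote Frobenius twists. This is the restriction to a root subgroup of the $r$-th Steinberg module for $SL_2$. We view $W_r$ as an $L$-module through $\chi$.

\begin{lemma} \label{lem:steinberg}
With this notation the following hold.
\begin{enumerate}
\item The object $\bigotimes_{i<r} \mathbf{1} \kos b_i$ lies in $\thick(W_r)$.
\item If a self-map $g$ in $D^b(L)$ becomes nilpotent over $L'$, then $g \otimes W_r$ is nilpotent for some $r$.
\item If $z \in H(L')$ is homogeneous and $L$-invariant, then for some $r$ there is a self-map of $W_r$ whose restriction to $L'$ is $z \otimes W_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Differentiation gives an exact sequence $0 \to \mathbf{1} \to W \to W \to \mathbf{1} \to 0$. Its class in $\opH^2(\Ga)$ has weight $p$ for the scaling action, and it is nonzero on $\Gar{1}$. By \eqref{eq:additive} it is a nonzero multiple of $\beta(\mathrm{id})$. So $\mathbf{1} \kos b_i$ is, up to shift, a complex $W^{(i)} \to W^{(i)}$. The terms of the tensor product of these complexes are direct sums of copies of $W_r$.

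For the other two parts, let $B$ be the union of the $SL_2$-algebras $\End(W_r)$ along the maps $f \mapsto f \otimes 1$. If $Y$ is a finite-dimensional $SL_2$-module, then $Y \otimes W_r$ has a good filtration for large $r$. Since $W_r$ is a Weyl module, $\opH^i(SL_2,Y \otimes \End(W_r))=0$ for $i>0$ and large $r$; see \cite{CPSK} or \cite[II.4]{Jantzen}. Hence $\opH^i(SL_2,Y \otimes B)=0$ for $i>0$ and all rational modules $Y$. The variety $SL_2/\Ga \cong \mathbb{A}^2 \setminus \set{0}$ is covered by two affine open sets, so the functors $R^j\ind_{\Ga}^{SL_2}$ vanish for $j \geq 2$. The spectral sequence for induction and the tensor identity \cite[I.4.5, I.4.8]{Jantzen} now give $\opH^2(\Ga,B)=0$. As $\Ga$ is unipotent, $B$ has an injective resolution
\begin{equation} \label{eq:resolution}
0 \to B \to J^0 \to J^1 \to 0
\end{equation}
over $\Ga$. This is also an injective resolution over the image $L/L'$ of $\chi$. So each $J^i$ is, as an $L$-module, a direct sum of copies of $\ind_{L'}^L \mathbf{1}$.

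(2) Let $g$ be a self-map of $X$. Replacing $g$ by a power, we may assume that it vanishes over $L'$. Induction from $L'$ is exact because $L/L'$ is affine, so $\Ext_L^\bullet(X,X \otimes J^i)$ is a direct sum of copies of $\Ext_{L'}^\bullet(X,X)$. Precomposition with $g$ kills these groups. By \eqref{eq:resolution}, precomposition with $g^2$ kills $\Ext_L^\bullet(X,X \otimes B)$. Therefore $g^2$ composes to zero with the unit map $X \to X \otimes \End(W_r)$ for some $r$. By adjunction, $g^2 \otimes W_r=0$.

(3) By \eqref{eq:resolution}, the Lyndon--Hochschild--Serre spectral sequence
\[
\opH^i(L/L',\opH^j(L') \otimes B) \Rightarrow \opH^{i+j}(L,B)
\]
is concentrated in the columns $i=0$ and $i=1$. So the invariant class $z \otimes 1$ is the restriction of a class in $\Hbul(L,B)$. That class comes from $\Hbul(L,\End(W_r))$ for some $r$.
\end{proof}

\begin{proposition} \label{prop:descent}
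If every $b_i$ is nilpotent, then restriction $H(L) \to H(L')^L$ is an $F$-isomorphism.
\end{proposition}

\begin{proof}
By (K2) and Lemma \ref{lem:steinberg}(1), we have $\mathbf{1} \in \thick(W_r)$ for every $r$. Lemma \ref{lem:steinberg}(2) and (K3) then show that a self-map in $D^b(L)$ is nilpotent if it is nilpotent over $L'$. In particular, the kernel of restriction consists of nilpotent elements.

For the image we follow the argument of Hopkins and Smith for $v_n$ self-maps \cite[\S3]{HS}. Let $z \in H(L')^L$ be homogeneous. Call a self-map $g$ of $X$ a \emph{$z$-map} if its restriction to $L'$ is $z^q \otimes X$ for some power $q$ of $p$. In that case the self-maps $g \otimes 1$ and $1 \otimes g^*$ of $X \otimes X^*$ commute, and they agree over $L'$. Their difference is thus nilpotent, so their $p^e$-th powers are equal for large $e$. Hence $g^{p^e}$ commutes with every endomorphism of $X$.

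It follows that a summand of an object with a $z$-map has a $z$-map. Now suppose that $X$ and $Y$ have $z$-maps, and let $f \colon X \to Y$ be a morphism with cone $Z$. We may assume that the two $z$-maps have the same exponent $q$. By the previous paragraph applied to $X \oplus Y$, we may also assume that they commute with $f$. Complete them to a morphism of triangles by a self-map $g$ of $Z$. Over $L'$, the difference between this morphism of triangles and $z^q$ vanishes on $X$ and $Y$. So $g-z^q \otimes Z$ has square zero over $L'$. Its two terms commute, and therefore $g^p$ is a $z$-map.

The objects that have a $z$-map thus form a thick subcategory. It contains some $W_r$ by Lemma \ref{lem:steinberg}(3), so it contains $\mathbf{1}$. This means that some $z^q$ is a restriction from $L$.
\end{proof}

\subsection{Detecting nilpotence}

For finite group schemes the next result is due to Quillen, to Suslin, Friedlander, and Bendel, and to Bendel \cite{Quillen,SFB2,Bendel}. Its last step is Serre's argument with Steenrod operations, in the form used in \cite{SFB2,Bendel}.

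\begin{proposition} \label{prop:detect}
Let $U$ be a purely even unipotent group scheme of finite type over $k$, and let $z \in H(U)$ be homogeneous and not nilpotent. Then for some $K$ there is an additive subgroup of $U_K$ on which $z$ is not nilpotent.
\end{proposition}

\begin{proof}
Choose $K$ and $E \subseteq U_K$ so that $z$ is not nilpotent on $E$, but is nilpotent on every proper subgroup of $E_{K'}$ for every extension $K'$ of $K$. Such a pair exists, since otherwise we would obtain an infinite descending chain of subgroups of $U$ over the union of a tower of fields. We will show that $E$ is additive. Let $\chi_1,\chi_2,\ldots$ be a basis of $N=\Hom(E,\Ga)$.

\emph{Step 1: construction of a linear form on $N$.} Let $w \in \opH^2(\Gar{1})$ be the polynomial generator. For an object $X$ of the derived category of $E \times \Gar{1}$, over any extension field, set
\[
\mathcal{H}(X)=\Hbul(E \times \Gar{1},X)[z^{-1},w^{-1}].
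\]
Then $\mathcal{H}(\mathbf{1}) \neq 0$ by the K\"unneth formula. Suppose that $\mathcal{H}(X) \neq 0$ over an algebraically closed field, and consider the operator $u=\beta(\chi_n)/w$ on this space. After a field extension there is a scalar $c_n$ such that $u-c_n$ is not bijective: take an eigenvalue of $u$ if there is one, and a new transcendental if there is none. By induction we obtain an algebraically closed extension $K'$ and scalars $c_1,c_2,\ldots \in K'$ such that the objects
\[
X_n = \bigotimes_{i \leq n} \mathbf{1} \kos (\beta(\chi_i)-c_iw)
\]
satisfy $\mathcal{H}(X_n) \neq 0$ for all $n$. Replace $K$ by $K'$.

Let $\phi \colon N \to K$ be the linear form with $\phi(\chi_i)^p=c_i$. For $f \in S^d(\beta N)$, let $f(\phi)$ be the scalar obtained by substituting $\phi(\chi)^p$ for each $\beta(\chi)$. By (K1), the class $f-f(\phi)w^d$ acts nilpotently on $X_n$ for large $n$. Consequently:
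\begin{equation} \label{eq:point}
\text{if $f$ maps to zero in $\Hbul(E)$, then $f(\phi)=0$.}
\end{equation}
For $i \geq 0$, define a linear form $\phi_i$ on $N$ by $\phi_i(\chi)=\phi(\chi^{p^i})^{1/p^i}$.

\emph{Step 2: the $\phi_i$ have no common kernel.} Suppose that $\chi \neq 0$ is killed by every $\phi_i$. The class $z$ is nilpotent on the proper subgroup $\ker \chi$. By Lemma \ref{lem:steinberg} and (K3), it acts nilpotently on $Y=\bigotimes_{i<r} \mathbf{1} \kos \beta(\chi^{p^i})$ for some $r$. For large $n$, the classes $\beta(\chi^{p^i})$ with $i<r$ act nilpotently on $X_n$, so $X_n \in \thick(Y \otimes X_n)$ by (K2). Then $z$ acts nilpotently on $X_n$, which contradicts $\mathcal{H}(X_n) \neq 0$.

\emph{Step 3: conclusion.} Let $\overline{E}$ be the additive quotient of $E$ whose coordinate algebra is generated by $N$, and suppose that $\overline{E} \neq E$. Inflation is bijective on $\opH^1$. Since $E$ is unipotent, the five-term exact sequence gives a nonzero class $\kappa$ in the kernel of $\opH^2(\overline{E}) \to \opH^2(E)$. By \eqref{eq:additive} we can write $\kappa=\omega+\beta(\eta)$, with $\omega=\sum_l \gamma_l \wedge \delta_l \in \Lambda^2(N)$ and $\eta \in N$.

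The kernel of inflation is stable under the Steenrod operations $\cP^i$ and $\beta\cP^i$; see \cite[\S11]{May} or \cite{Wilkerson}. For $\chi \in N$, the only nonzero operations on $\chi$ and on $\beta(\chi)$ are, up to sign,
\[
\cP^0\chi=\chi^p, \qquad \beta\cP^0\chi=\beta(\chi), \qquad \cP^0\beta(\chi)=\beta(\chi^p), \qquad \cP^1\beta(\chi)=\beta(\chi)^p.
\]
Let $i \geq 0$ and $j \geq 1$. Apply to $\kappa$ first $(\cP^0)^i$, then $\beta\cP^0$, then the $j-1$ operations $\cP^1,\cP^p,\ldots,\cP^{p^{j-2}}$, and last $\beta\cP^{p^{j-1}}$. By the Cartan formula the result is, up to sign,
\[
\sum_l \Big( \beta(\gamma_l^{p^i})^{p^j} \beta(\delta_l^{p^{i+j}}) - \beta(\delta_l^{p^i})^{p^j} \beta(\gamma_l^{p^{i+j}}) \Big).
\]
Its value at $\phi$ is the $p^{i+j+1}$-th power of $(\phi_i \wedge \phi_{i+j})(\omega)$, and this is zero by \eqref{eq:point}. By Step 2, the $\phi_i$ span the dual of each finite-dimensional subspace of $N$. Hence $\omega=0$. Then $(\cP^0)^i\kappa=\beta(\eta^{p^i})$, so $\phi_i(\eta)=0$ for all $i$, and $\eta=0$. This contradicts $\kappa \neq 0$.
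\end{proof}

\begin{corollary} \label{cor:nilpotent}
Let $P_t \subseteq P$ be the subgroup defined by $\xi_1=\cdots=\xi_{t-1}=0$. For $s \geq t$, the class $\beta(\xi_t^{p^s}) \in \opH^2(P_t)$ is nilpotent.
\end{corollary}

\begin{proof}
Let $U$ be the quotient of $P_t$ with coordinates $\xi_t,\ldots,\xi_{pt}$. By Proposition \ref{prop:detect} it suffices to show that $\xi_t^{p^t}$ vanishes on every additive subgroup $E \subseteq U_K$. Since $E$ is commutative, the formula for $\Delta(\xi_{2t})$ shows that $\xi_t \otimes \xi_t^{p^t}$ is symmetric. So $\xi_t^{p^t}=c\,\xi_t$ on $E$ for some $c \in K$. For $g \in E(K)$, the coefficient of $F^{pt}$ in $g^p=1+(g-1)^p$ is a power of $\xi_t(g)$. Since $g^p=1$, we get $\xi_t(g)=0$. Thus $\xi_t$ is nilpotent on $E$, and the equation $\xi_t^{p^t}=c\,\xi_t$ forces $\xi_t^{p^t}=0$.
\end{proof}

\subsection{The profinite subgroup}

Set $r_t=t(t+1)/2$. Define $G_t \subseteq G$ by the equations $\xi_i^{p^{r_i}}=0$ for $1 \leq i \leq t$, so that $G_0=G$. The homomorphism $G \to P$ that raises each $\xi_i$ to the power $p^{r_{t-1}}$ maps $G_{t-1}$ into $P_t$. Pulling back $\xi_t^{p^t}$ along it, we see by induction that
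\[
\chi_t=\xi_t^{p^{r_t}} \colon G_{t-1} \to \Ga
\]
is a homomorphism with kernel $G_t$. All the classes $\beta(\chi_t^{p^i})$ are nilpotent, by Corollary \ref{cor:nilpotent}. The $i$-th coefficient of a conjugate of $\xi$ lies in the ideal generated by $\xi_1,\ldots,\xi_i$, so $G_t$ is normal in $G$. Set $D=\bigcap_t G_t$. The following is our version of Palmieri's reduction \cite{Pal3}.

\begin{theorem} \label{thm:reduction}
For every subgroup $G' \subseteq G$, restriction $H(G') \to H(G' \cap D)^{G'}$ is an $F$-isomorphism.
\end{theorem}

\begin{proof}
Put $G'_t=G' \cap G_t$. Then $\Hbul(G' \cap D)$ is the colimit of the $G'$-algebras $\Hbul(G'_t)$. Taking invariants commutes with filtered colimits, and $G'$ acts trivially on $\Hbul(G')$. So it suffices to show that each map $H(G'_{t-1})^{G'} \to H(G'_t)^{G'}$ is an $F$-isomorphism.

By Proposition \ref{prop:descent}, the kernel consists of nilpotent elements, and any homogeneous $z \in H(G'_t)^{G'}$ has a $p^e$-th power that lifts to some $z' \in H(G'_{t-1})$. Let $\rho$ denote the coaction of $k[G']$. The difference $\rho(z')-z' \otimes 1$ restricts to zero on $G'_t$, so it is nilpotent. Its two terms commute. Hence $(z')^q$ is $G'$-invariant for every large power $q$ of $p$.
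\end{proof}

\section{The cohomological spectrum} \label{sec:spectrum}

\subsection{The $F$-isomorphism}

The ring $\Hbul(\E)$ is the colimit of the rings $\Hbul(\E_r)$. Modulo nilpotents it is the polynomial ring on the classes $\beta(\mu_s)$ and on the class $\zeta \in \opH^1(\E)$ of $\epsilon$. Let $\ev \colon \Hbul(\E) \to k$ be the ring homomorphism that sends $\beta(\mu_0)$ and $\zeta$ to $1$ and sends $\beta(\mu_s)$ to $0$ for $s>0$.

Let $G'$ be a subgroup of $G$. Let $V' \subseteq V$ be the closed set of points $v$ for which $\nu_v$ factors through $G'$, and let $R'$ be its reduced coordinate ring. Write $(R')^{G'}$ for the ring of functions that are constant on the $G'(K)$-orbits in $V'(K)$ for every $K$. For $G'=G$ this is $R^P$.

Identities over a reduced ring can be checked at its points. So by Theorem \ref{thm:homs}, the formulas \eqref{eq:nu} define a homomorphism $\nu \colon \E_{R'} \to G'_{R'}$. It factors through $D'=G' \cap D$, because $\xi_t^{p^t}=0$ in \eqref{eq:nu} by Corollary \ref{cor:cube}. Define
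\[
\psi \colon \Hbul(D') \xrightarrow{\ \nu^*\ } \Hbul(\E) \otimes R' \xrightarrow{\ \ev \otimes 1\ } R',
\]
so that $\psi(z)(v)=\ev(\nu_v^*z)$. We also write $\psi$ for the composite of this map with restriction from $G'$. The image of that composite lies in $(R')^{G'}$, since inner automorphisms act trivially on cohomology.

The next proposition is a profinite form of the theorem of Drupieski and Kujawa on the spectrum of an infinitesimal unipotent supergroup \cite{DK2}.

\begin{proposition} \label{prop:profinite}
The map $\psi \colon H(D') \to R'$ is an $F$-isomorphism.
\end{proposition}

\begin{proof}
Let $D'_n$ be the quotient of $D'$ whose coordinate algebra is generated by the $\xi_i$ and $\tau_i$ with $i \leq n$. It is infinitesimal and unipotent, of height at most $r_n$. The ring $H(D')$ is the colimit of the rings $H(D'_n)$.

We first show that each generator of $R'$ has a $p^e$-th power in the image. It suffices to treat $G'=G$. Fix $n \geq 1$ and put $r=r_n$. Then $D_n=Q \ltimes O$, where $Q$ is purely even and $O \cong (\Ga^-)^{n+1}$. The composite of $\nu$ with the projection to $Q$ factors through $\Gar{r}$, whose coordinate is $\theta=\mu_{r-1}$, and we have $x_r=\beta(\mu_0)$. For $t \leq n$, the function $y_{t,s}$ is the coefficient of $\mu_s$ in the image of $\xi_t$, so it is pulled back from $V_r(Q)$. By Theorem \ref{thm:SFB}, its $p^r$-th power lies in the image of $\psi$.

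Next, $\Hbul(O)$ is the polynomial ring on the classes $[\tau_0],\ldots,[\tau_n]$. The element $[\tau_n]^{p^r}$ is $Q$-invariant, because $Q$ has height at most $r$. The Koszul resolution of the trivial $O$-module is a resolution by $D_n$-modules, so each $Q$-invariant polynomial defines a class in $H(D_n)$. This construction is natural for homomorphisms of such semidirect products. The class defined by $[\tau_n]^{p^r}$ therefore pulls back along $\nu$ to $(a_n\zeta)^{p^r}$, and its image under $\psi$ is $a_n^{p^r}$.

Now we treat the kernel. The quotients of $\Gar{r}$ are given by powers of the Frobenius map. So over a field, and hence over any reduced ring, a homomorphism $\E \to D'_n$ factors through $\E_{r_n}$. It follows that the functor $B \mapsto \Hom(\E_B,(D'_n)_B)$ on reduced $k$-algebras is represented by a reduced algebra $R_n$. The colimit of the $R_n$ represents homomorphisms $\E \to D'$. By Theorem \ref{thm:homs}, its points are those of $V'$.

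Let $z \in H(D'_n)$ satisfy $\psi(z)=0$. Pulling $z$ back along the universal homomorphism and applying $\ev$ gives an element of $R_n$ that vanishes at every point of the colimit. After increasing $n$, this element is zero. That is, $\ev(\varphi^*z)=0$ for every homomorphism $\varphi \colon \E_K \to (D'_n)_K$.

Let $E \cong \Gar{r} \times \Ga^-$ be a subgroup of $(D'_n)_K$, with coordinates $\theta$ and $\epsilon$. For any scalars $c,c_0,\ldots,c_{r-1}$ there is a homomorphism $\varphi \colon \E_K \to E$ given by $\theta \mapsto \sum_i c_i\mu_i$ and $\epsilon \mapsto c\epsilon$. The map $\ev \circ \varphi^*$ sends $x_i$ to $c_{i-1}^{p^i}$ and $\zeta$ to $c$. These maps exhaust the $K$-points of $\Spec H(E)$, so $z$ is nilpotent on $E$. The same argument applies to subgroups isomorphic to $\Gar{r}$. By Theorem \ref{thm:BIKP}, the class $z$ is nilpotent.
\end{proof}

\begin{theorem} \label{thm:main}
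The homomorphism $\psi \colon \Ext_\A(\Fp,\Fp) \to R^P$ is an $F$-isomorphism. More generally, if $\mathcal{C} \subseteq \A$ is a Hopf subalgebra and $G' \subseteq G$ is the corresponding subgroup, then $\psi \colon \Ext_{\mathcal{C}}(\Fp,\Fp) \to (R')^{G'}$ is an $F$-isomorphism.
\end{theorem}

\begin{proof}
The kernel consists of nilpotent elements, by Theorem \ref{thm:reduction} and Proposition \ref{prop:profinite}. Let $f \in (R')^{G'}$. After replacing $f$ by a $p^e$-th power, we have $f=\psi(z)$ for some $z \in H(D')$. Let $\rho$ be the coaction of $k[G']$, and consider the image of $\rho(z)-z \otimes 1$ under the map
\[
\Hbul(D') \otimes k[G'] \longrightarrow R' \otimes k[G']_{\mathrm{red}}.
\]
The target is reduced because $k$ is perfect. The image vanishes at every point, because $f$ is invariant and $v \mapsto \nu_v$ is equivariant. So the image is zero. The kernel of the displayed map consists of nilpotent elements, and hence $\rho(z)-z \otimes 1$ is nilpotent. As in the proof of Theorem \ref{thm:reduction}, some $p^e$-th power of $z$ is then $G'$-invariant. By that theorem, a further such power is a restriction from $G'$.
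\end{proof}

\subsection{Irreducible components}

\begin{theorem} \label{thm:components}
The minimal prime ideals of $\Ext_\A(\Fp,\Fp)$ are
\[
\psi^{-1}(I_{0,0}), \qquad \psi^{-1}(I_{1,0}), \qquad \text{and} \qquad \psi^{-1}(I_{m,h}) \quad \text{for } 1 \leq h \leq m.
\]
These ideals are pairwise distinct.
\end{theorem}

\begin{proof}
An $F$-isomorphism induces a homeomorphism of spectra. So we must show that the ideals $I_\sigma \cap R^P$, for $\sigma \in \Sigma$, are distinct and are the minimal primes of $R^P$.

Let $J_\sigma$ be the intersection of the $I_{\sigma'}$ with $\sigma' \in \Sigma \setminus \set{\sigma}$. It is a $P$-submodule of $R$. By Theorem \ref{thm:strata} it is nonzero, and it meets $I_\sigma$ in zero because $R$ is reduced. As $P$ is unipotent, $J_\sigma$ contains a nonzero invariant. This invariant shows that $I_{\sigma'} \cap R^P \not\subseteq I_\sigma \cap R^P$ for all $\sigma' \neq \sigma$.

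A minimal prime of a subring is always the contraction of a minimal prime of the larger ring. So every minimal prime of $R^P$ is one of the $I_\sigma \cap R^P$. Since there are no inclusions among these primes, all of them are minimal.
\end{proof}

\subsection{Examples}

Conjugation changes $\Xi_t$ by a linear combination of elements $\Xi_l^{p^i}$ with $l<t$. These have height less than $t$, by Corollary \ref{cor:cube}. So the function $y_{t,t-1}$ is $P$-invariant. By Theorem \ref{thm:main} there is a class $z_t \in \Ext_\A(\Fp,\Fp)$ such that $\psi(z_t)$ is a power of $y_{t,t-1}$. For $t=1$ one may take $z_1=\beta(\xi_1)$, the class usually called $b_0$.

\begin{corollary} \label{cor:products}
No $z_t$ is nilpotent. For $s<t$, the product $z_sz_t$ is non-nilpotent if and only if $t=2s$. The product of any three distinct classes $z_t$ is nilpotent.
\end{corollary}

\begin{proof}
The function $y_{t,t-1}$ is nonzero at $(a,\Xi)$ exactly when $\Xi_t$ has height $t$. On $V_{m,0}$ this can happen only for $t=m$, and it does happen there. On $V_{m,h}$ with $h \geq 1$ we may assume \eqref{eq:normal}, by invariance. For $m \leq t<m+h$, the coefficient $\Xi_t$ has height at most $h \leq m$, so it has height $t$ only if $t=m=h$. For $t \geq m+h$ it has height at most $m+h$, so it has height $t$ only if $t=m+h$. Thus at most two of the functions $y_{t,t-1}$ are nonzero at any point, and if there are two, then their indices are $m$ and $2m$. By \eqref{eq:toprow}, both are nonzero at a general point of $V_{m,m}$. Now apply Theorem \ref{thm:main}.
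\end{proof}

In particular, the classes $z_mz_{2m}$ are not nilpotent, although they vanish on every $V_{n,0}$ and so become nilpotent on every $E_n$. The failure of elementary detection that Wilkerson found for a subalgebra therefore occurs in the cohomology of $\A$ itself.

\begin{example}
The closure of $V_{m,1}$ is a coordinate subspace. The first stratum that is not of this kind is $V_{2,2}$. Its points in the form \eqref{eq:normal} have $y_{1,0}=0$, $y_{2,1} \neq 0$, and $\Xi_3=c\,\Xi_2$ for a scalar $c$. They satisfy $y_{t,s}=0$ for $s \geq 4$, and
\[
y_{2,1} \Big( (y_{t,2})^{p^2} + c\,(y_{t-1,3})^{p^3} \Big) = y_{2,0}\,(y_{t,3})^{p^2} \quad \text{for all } t \geq 4.
\]
\end{example}

\begin{example}
Let $\mathcal{C} \subseteq \A$ be the algebra of reduced powers, so that $G'=P$ and $V'$ is defined by $a=0$. By Proposition \ref{prop:normal}, the open subset of $V'$ where $y_{1,0} \neq 0$ has as its remaining coordinates the $y_{t,0}$ and $y_{t,1}$ for $t \geq 2$, with no relations. Conjugation by $1+gF^i$ fixes $\Xi_t$ for $t \leq i$ and subtracts $g^p\,\Xi_1$ from $\Xi_{i+1}$. So each orbit in this open set contains exactly one point with $y_{t,0}=0$ for all $t \geq 2$. The coordinates of that point lie in the perfection of $R'[y_{1,0}^{-1}]$. Hence $\Ext_{\mathcal{C}}(\Fp,\Fp)[b_0^{-1}]$, modulo nilpotents, has the same perfection as
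\[
\Fp[\,y_{1,0}^{\pm 1},\ y_{2,1},\ y_{3,1},\ y_{4,1},\ \ldots\,].
\]
For $p=3$ this localization was studied by Belmont \cite{Belmont}.
\end{example}

\begin{thebibliography}{99}

\bibitem{Belmont} E.~Belmont, \emph{Localizing the $E_2$ page of the Adams spectral sequence}, Algebr. Geom. Topol. \textbf{20} (2020).

\bibitem{Bendel} C.~P. Bendel, \emph{Cohomology and projectivity of modules for finite group schemes}, Math. Proc. Cambridge Philos. Soc. \textbf{131} (2001), 405--425.

\bibitem{BIKP} D.~Benson, S.~B. Iyengar, H.~Krause, and J.~Pevtsova, \emph{Detecting nilpotence and projectivity over finite unipotent supergroup schemes}, Selecta Math. (N.S.) \textbf{27} (2021), arXiv:1901.08273.

\bibitem{CPSK} E.~Cline, B.~Parshall, L.~Scott, and W.~van der Kallen, \emph{Rational and generic cohomology}, Invent. Math. \textbf{39} (1977), 143--163.

\bibitem{DG} M.~Demazure and P.~Gabriel, \emph{Groupes alg\'ebriques, Tome I}, Masson, Paris, 1970.

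\bibitem{DK1} C.~M. Drupieski and J.~R. Kujawa, \emph{On support varieties for Lie superalgebras and finite supergroup schemes}, J. Algebra \textbf{525} (2019), arXiv:1601.04565.

\bibitem{DK2} C.~M. Drupieski and J.~R. Kujawa, \emph{Support schemes for infinitesimal unipotent supergroups}, Adv. Math. \textbf{384} (2021), arXiv:1811.04840.

\bibitem{HS} M.~J. Hopkins and J.~H. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. (2) \textbf{148} (1998), 1--49.

\bibitem{Jantzen} J.~C. Jantzen, \emph{Representations of algebraic groups}, second ed., Math. Surveys Monogr., vol. 107, Amer. Math. Soc., 2003.

\bibitem{May} J.~P. May, \emph{A general algebraic approach to Steenrod operations}, The Steenrod algebra and its applications, Lecture Notes in Math., vol. 168, Springer, 1970, pp.~153--231.

\bibitem{Milnor} J.~Milnor, \emph{The Steenrod algebra and its dual}, Ann. of Math. (2) \textbf{67} (1958), 150--171.

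\bibitem{Pal1} J.~H. Palmieri, \emph{Quillen stratification for the Steenrod algebra}, Ann. of Math. (2) \textbf{149} (1999), 421--449.

\bibitem{Pal2} J.~H. Palmieri, \emph{Stable homotopy over the Steenrod algebra}, Mem. Amer. Math. Soc. \textbf{151} (2001), no.~716.

\bibitem{Pal3} J.~H. Palmieri, \emph{Toward Quillen stratification for the odd primary Steenrod algebra}, preprint, 2026, arXiv:2611.04013.

\bibitem{Quillen} D.~Quillen, \emph{The spectrum of an equivariant cohomology ring I, II}, Ann. of Math. (2) \textbf{94} (1971), 549--602.

\bibitem{QV} D.~Quillen and B.~B. Venkov, \emph{Cohomology of finite groups and elementary abelian subgroups}, Topology \textbf{11} (1972), 317--318.

\bibitem{Serre} J.-P. Serre, \emph{Sur la dimension cohomologique des groupes profinis}, Topology \textbf{3} (1965), 413--420.

\bibitem{SFB1} A.~Suslin, E.~M. Friedlander, and C.~P. Bendel, \emph{Infinitesimal $1$-parameter subgroups and cohomology}, J. Amer. Math. Soc. \textbf{10} (1997), 693--728.

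\bibitem{SFB2} A.~Suslin, E.~M. Friedlander, and C.~P. Bendel, \emph{Support varieties for infinitesimal group schemes}, J. Amer. Math. Soc. \textbf{10} (1997), 729--759.

\bibitem{Wilkerson} C.~Wilkerson, \emph{The cohomology algebras of finite dimensional Hopf algebras}, Trans. Amer. Math. Soc. \textbf{264} (1981), 137--150.

\end{thebibliography}

\end{document}
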